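\documentclass[letterpaper]{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ii}{\mathrm i}

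\begin{document}

\title[Optimal Concentration and Local Statistics for Brownian Bridges]{Optimal Concentration and Local Statistics for Non-intersecting Brownian Bridges With Rough Boundary Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n$ non-intersecting Brownian bridges confined between two walls. If their limit shape has no empty facets and has five bounded derivatives, we show that all paths stay within $O(n^{-1}\log n)$ of it, and that this order is sharp. If no regularity is assumed at the boundary, we obtain the bound $O(n^{-1}\log^2 n)$. For arbitrary boundary data, we prove convergence to the extended sine process at every point where the limit shape is differentiable with positive and finite density. At a wall we prove convergence to the extended Bessel process of parameter $\frac12$, as predicted by Aggarwal and Huang.
\end{abstract}

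\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

Brownian paths conditioned never to meet entered the literature through Dyson's dynamics for random matrix spectra \cite{Dys} and de Gennes's model of fibers \cite{dG}. They form one of the simplest random surfaces with a hard constraint, and they are a continuous counterpart of lozenge tilings. Two questions about a large system are basic. How far can the paths stray from their limit shape, and what do they look like at the scale of their spacing?

Our model consists of $n$ Brownian bridges $x_1,\dots,x_n$ of variance $n^{-1}$ on $[0,T]$, with prescribed endpoints, conditioned on $f<x_1<\dots<x_n<g$. Here the \emph{walls} $f$ and $g$ are continuous functions. One expects that $x_j(t)\approx G(t,j/n)$, where the limit shape $G$ solves
\begin{equation}\label{pde}
\cN G:=\partial_t^2G+\pi^2(\partial_yG)^{-4}\,\partial_y^2G=0 .
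\end{equation}

Without walls, the model is tied to random matrices. Its limit shape was found by Guionnet--Zeitouni \cite{GZ} and Guionnet \cite{Gui}, and Huang \cite{Hua} proved rigidity and soft edge universality under regularity hypotheses. Bulk universality for Dyson Brownian motion is known in great generality, from Johansson \cite{Joh01} to Landon--Sosoe--Yau \cite{LSY}. Multi-time versions for infinite systems are due to Katori--Tanemura \cite{KT} and Assiotis--Li \cite{AL}. For the Gaussian Unitary Ensemble, the largest deviation of a bulk eigenvalue has order $n^{-1}\log n$; see Claeys--Fahs--Lambert--Webb \cite{CFLW}.

With walls, exact formulas have been analyzed for straight walls and special endpoints \cite{TW,FV,LW}. The strongest general results that we know of are those of Aggarwal--Huang \cite{AH}. They assume that $\partial_yG$ is bounded away from $0$ and $\infty$, and that $G$ has $m+1\ge5$ bounded derivatives up to the boundary. They prove concentration with error $n^{2/m-1+o(1)}$ \cite[Theorem 1.4]{AH}. If $m\ge2^{25}$, they also prove convergence to the sine process at a fixed time \cite[Theorem 1.5]{AH}. They leave multi-time statistics open, and they predict Bessel statistics at the walls.

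We strengthen both theorems and confirm the prediction. For $m=4$, the error $n^{-1/2+o(1)}$ is replaced by $Cn^{-1}\log n$, and we prove a matching lower bound. Removing all boundary regularity costs one more logarithm. For bulk statistics we remove the hypotheses on the boundary data altogether: if the paths are asymptotically flat on some large box, then they converge to the extended sine process at its center. This is a Brownian analog of Aggarwal's universality theorem for lozenge tilings \cite{Agg}. It can also be seen as a bulk analog of the characterization of the Airy line ensemble in \cite{AH2}.

We now describe the proofs. Concentration is obtained by lowering a barrier in small steps, using monotone comparison with a local model at each step. This scheme is due to Laslier--Toninelli \cite{LT} and was developed in \cite{Agg,AH}. The local models of \cite{AH} match only a Taylor polynomial of the barrier, which is the source of the loss $n^{2/m}$. Our first new ingredient is a local model that matches any nearly flat profile $\phi$ exactly. It consists of non-intersecting Brownian motions in an external potential whose gradient is $\cN\phi$. As in \cite{Hua}, we view it as a Dyson Brownian motion with drift, up to a Feynman--Kac correction. We control the correction by an $L^2$ estimate relative to a time-dependent log-gas, in the spirit of Yau's relative entropy method \cite{Yau}. The log-gas is handled by a change of variables, as in \cite{Joh98}.

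For local statistics we trap the paths between two Dyson Brownian motions with small drifts, an idea taken from \cite{Agg,AH}. Our second new ingredient is that this trapping also gives an equicontinuity estimate from arbitrary flat boundary data. It can replace the Harnack inequality in an improvement of flatness argument, of the kind used by Savin \cite{Sav} for elliptic equations. Iterating that argument carries flatness from the macroscopic scale down to a scale where Dyson Brownian motion takes over.

\subsection{Bridge Ensembles and the Limiting Kernels}

We label paths from bottom to top; the map $x\mapsto-x$ converts to the convention of \cite{AH}. We take all boundary data to be strictly ordered. Data with ties are defined by a limit, and our bounds pass to that limit. The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\begin{definition}
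A \emph{box} is a rectangle $\cB=[t_1,t_2]\times[j_1,j_2]$ with $j_1,j_2\in\ZZ$. We write $\cB_r(z)=z+[-r,r]^2$ and $\cB_r=\cB_r(0)$. Continuous paths $X_{j_1}<\dots<X_{j_2}$ on $[t_1,t_2]$ are viewed as a function $X(t,j)=X_j(t)$ on the points of $\cB$ with integer second coordinate. Comparisons between $X$ and a function $\phi(t,y)$ refer to these points.

The \emph{boundary data} $\fb$ of $X$ are its values on $\partial\cB$. They are \emph{$h$-flat} if $|X_j(t)-j|\le h$ on $\partial\cB$. Let $\fQ^\fb$ be the law under which the inner paths are Brownian bridges of variance $1$ with these endpoints, conditioned on strict ordering. For a continuous function $V(t,x)$, let $\fQ_V^\fb$ be the probability measure obtained from $\fQ^\fb$ by reweighting with $\exp(-\sum_j\int V(t,X_j(t))\,dt)$.

We call $X$ a \emph{$V$-ensemble} if its conditional law given its boundary data $\fb$ is $\fQ_V^\fb$. A \emph{bridge ensemble} is a $V$-ensemble with $V=0$. Both notions are preserved by restriction to a smaller box.
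\end{definition}

\begin{definition}
Let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. The \emph{extended sine process} is the determinantal process with kernel
\[
\mathcal K_{\sin}(s,x;t,y)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{k^2(t-s)/2+\ii k(x-y)}\,dk-\mathbf 1_{s>t}\,p_{s-t}(x-y).
\]
The \emph{extended Bessel process of parameter $\frac12$} is the determinantal process on $x>0$ with kernel $\mathcal K_{\sin}(s,x;t,y)-\mathcal K_{\sin}(s,-x;t,y)$.

A sequence of random families of paths $X$ \emph{converges locally} to one of these processes if
\begin{equation}\label{moments}
\EE\prod_{i=1}^k\sum_jF_i(X_j(t_i))
\end{equation}
converges to the corresponding moment, for all $k\ge1$, all times $t_i$, and all compactly supported Lipschitz functions $F_i$.
\end{definition}

Local convergence amounts to vague convergence of all multi-time correlation functions. Since the limits are determined by their moments, it implies convergence of the finite-dimensional laws of the point processes.

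\subsection{Results}

The concentration results are stated under the following assumption.

\begin{assumption}\label{ass}
Fix $\varepsilon\in(0,\frac12)$ and $B>1$. Let $T\in(0,B]$ and $\fR=(0,T)\times(0,1)$. Let $G\in C(\overline\fR)\cap C^2(\fR)$ solve \eqref{pde}, with $\varepsilon\le\partial_yG\le\varepsilon^{-1}$. Let $\varkappa\ge0$, and suppose that
\[
|f-G(\cdot,0)|\le\varkappa,\qquad |g-G(\cdot,1)|\le\varkappa,\qquad |x_j(t)-G(t,j/n)|\le\varkappa\quad\text{for $t\in\{0,T\}$ and all $j$}.
\]
Suppose also that at least one of the following holds.
\begin{itemize}
\item \emph{Smooth case:} the derivatives of $G$ of orders two to five are bounded by $B$ on $\fR$.
\item \emph{Rough case:} $T\ge B^{-1}$.
\end{itemize}
Set $\mathsf D=\max_{1\le j\le n}\sup_{t\in[0,T]}|x_j(t)-G(t,j/n)|$.
\end{assumption}

The hypotheses of \cite[Theorem 1.4]{AH} fall within the smooth case, for every $m\ge4$. The next two theorems are proved in Section~\ref{sec:conc}.

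\begin{thm}\label{upper}
Under Assumption~\ref{ass}, there are constants $c,C>0$, depending only on $\varepsilon$ and $B$, such that the following hold whenever $C\log n\le K\le n^{1/2}$.
\begin{enumerate}
\item In the smooth case, $\PP[\mathsf D>\varkappa+Kn^{-1}]\le e^{-cK}$.
\item In the rough case, $\PP[\mathsf D>\varkappa+Kn^{-1}\log n]\le e^{-cK}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{lower}
Under Assumption~\ref{ass} with $T\ge B^{-1}$, there is a constant $c=c(\varepsilon,B)>0$ such that $\PP[\mathsf D\le cn^{-1}\log n]\le e^{-n^{1/2}}$ for all large $n$.
\end{thm}

So $\mathsf D$ has exact order $n^{-1}\log n$ when both cases apply and $\varkappa=O(n^{-1}\log n)$. We do not know whether the second logarithm in the rough case is needed.

Our bulk theorem, proved in Section~\ref{sec:bulk}, does not use Assumption~\ref{ass}.

\begin{thm}\label{bulk}
For each integer $R\ge1$, let $X$ be a bridge ensemble on $\cB_R$ with deterministic, $o(R)$-flat boundary data. As $R\to\infty$, $X$ converges locally to the extended sine process.
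\end{thm}

To apply this to the original model near $z_0=(t_0,y_0)$, write $(\beta,a)=\nabla G(z_0)$ and set
\begin{equation}\label{zoom}
X_j(s)=\frac na\Big(x_{j+\lfloor ny_0\rfloor}\big(t_0+a^2s/n\big)-G(z_0)-\beta a^2s/n\Big).
\end{equation}

\begin{cor}\label{bulkcor}
\leavevmode
\begin{enumerate}
\item Under Assumption~\ref{ass}, if $\varkappa+n^{-1}\log^3n=o(\dist(z_0,\partial\fR))$, then \eqref{zoom} converges locally to the extended sine process. Here $G$, $T$ and $z_0$ may depend on $n$.
\item Let the boundary data be arbitrary, with infinite walls allowed. Suppose that $x_{\lfloor yn\rfloor}(t)\to G(t,y)$ in probability, uniformly near a fixed $z_0\in\fR$, where $G$ is any function that is differentiable at $z_0$ with $\partial_yG(z_0)>0$. Then the finite-dimensional laws of the point process \eqref{zoom} converge to those of the extended sine process.
\item Suppose that $(X_j)_{j\in\ZZ}$ is a bridge ensemble on every box, and that $R^{-1}\sup_{\partial\cB_R}|X_j(t)-j|\to0$ in probability. Then its point process is the extended sine process.
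\end{enumerate}
\end{cor}

The first part contains the universality statement of \cite[Theorem 1.5]{AH}. The second allows empty facets and soft edges elsewhere in the domain. Our last result is proved in Section~\ref{sec:edge}; by symmetry it also applies to the upper wall.

\begin{thm}\label{edge}
Under Assumption~\ref{ass}, fix $\alpha\in(0,1]$ and suppose that $\nabla G$ is $\alpha$-H\"older, uniformly in $n$. (In the smooth case this holds with $\alpha=1$.) Suppose that $f=G(\cdot,0)$ and $\varkappa\le n^{\alpha/50-1}$. Let $z_0=(t_0,0)$ with $\min\{t_0,T-t_0\}\ge n^{-1/2}$. Then the paths $(X_j)_{j\ge1}$ of \eqref{zoom} converge locally to the extended Bessel process of parameter $\frac12$.
\end{thm}

\subsection{Outline}

Section~\ref{sec:pre} gathers preliminary facts. Section~\ref{sec:conc} deduces Theorems~\ref{upper} and~\ref{lower} from the existence of local models, which are built in Section~\ref{sec:model}. Sections~\ref{sec:bulk} and~\ref{sec:edge} treat the bulk and the wall. The appendix proves two lemmas on Dyson Brownian motion by standard methods.

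\section{Non-intersecting Bridges, Dyson Brownian Motion, and Limit Shapes}\label{sec:pre}

This section records the tools used later.

\subsection{Invariances and Monotonicity}

The paths $nx_j(t/n)$, together with $nf(t/n)$ and $ng(t/n)$ as paths $0$ and $n+1$, form a bridge ensemble on $[0,nT]\times[0,n+1]$. The corresponding map $G\mapsto nG(\cdot/n)$ multiplies $\cN G$ by $n^{-1}$.

Bridge ensembles are preserved by shifts of time and label, and by the maps $X_j(t)\mapsto a^{-1}X_j(a^2t)+\alpha+\beta t$ with $a>0$. These maps preserve \eqref{pde}, and they can turn any affine function with $\partial_y\ell>0$ into $\ell(t,y)=y$. We call this \emph{normalizing}. The reflection $X_j\mapsto-X_{-j}$ converts upper bounds into lower bounds, so we usually prove only the former.

\begin{lem}\label{mono}
Let $\fb\le\fb'$ be boundary data on the same box. Suppose that $V(t,\cdot)$ is nonincreasing between the two extreme paths of $\fb'$. Then $\fQ^{\fb}$ is stochastically dominated by $\fQ_V^{\fb'}$.
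\end{lem}

\begin{proof}
For $V=0$ this is \cite[Lemmas 2.6 and 2.7]{CH}. The density of $\fQ_V^{\fb'}$ with respect to $\fQ^{\fb'}$ is increasing in the paths, so it remains to see that $\fQ^{\fb'}$ is positively associated. Impose the ordering only on a finite mesh of times. The values on the mesh then have a log-supermodular density, because $p_t(x-y)$ is log-supermodular and the constraints define a lattice. They are therefore associated by the FKG inequality \cite{KR}. Their linear interpolations converge weakly to $\fQ^{\fb'}$ as the mesh is refined, and association passes to the limit.
\end{proof}

\subsection{Dyson Brownian Motion Near a Lattice}

Let $H_t$ be a Hermitian Brownian motion with $\EE|(H_t)_{kl}|^2=t$. \emph{Dyson Brownian motion} from $a=(a_k)$ is the process of ordered eigenvalues of $\diag(a)+H_t$. It is also the Doob transform of killed Brownian motion by the Vandermonde determinant, so it is a bridge ensemble on every box.

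The \emph{confined process} consists of $N$ Brownian motions conditioned to stay ordered and inside $(0,N)$ forever. It is the Doob transform by $\det[\sin(\pi kx_j/N)]_{j,k=1}^N$. On bounded time intervals, it is the limit of bridges between the walls $0$ and $N$ whose final time tends to infinity.

An event holds \emph{with overwhelming probability} (w.o.p.) in a parameter $N$ if it fails with probability $O_D(N^{-D})$ for every $D$, uniformly in the other data. For a bounded function $e$, set
\[
\mathcal P_te(x)=\int\frac{t\,e(y)\,dy}{(y-x)^2+\pi^2t^2},\qquad\text{so that}\qquad|\nabla_{t,x}\mathcal P_te|\le Ct^{-1}\|e\|_\infty .
\]
The next two lemmas are proved in Appendix~\ref{app}.

\begin{lem}\label{dbm}
Let $W$ be Dyson Brownian motion from $a_{-N}<\dots<a_N$, where $|a_k-k|\le h$ and $1\le h\le N^{1/2}$. Put $e(y)=a_k-y$ for $y\in[k-\frac12,k+\frac12)$, and $e(y)=0$ for $|y|>N+\frac12$. Then w.o.p.\ the following hold for all $|j|\le N^{1/2}$ and $0\le t\le N^{1/2}$.
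\begin{enumerate}
\item $\min_k(a_k-k)-\log^5N\le W_j(t)-j\le\max_k(a_k-k)+\log^5N$.
\item If $t\ge Ch$, then $|W_j(t)-j-\mathcal P_te(j)|\le C(h^2/t+\log^5N)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{kernel}
Let $S\to\infty$ and $N\ge S^2$, and let the initial data satisfy $|a_k-k|\le S^{1/2}$. Dyson Brownian motion from $(a_k)_{|k|\le N}$ and the confined process from $(a_k)_{1\le k\le N}$ are determinantal. After time is shifted by $S$, their kernels differ from the extended sine and Bessel kernels, respectively, by $o(1)$, locally uniformly in all four variables.
\end{lem}

\subsection{Interior Estimates for Limit Shapes}

\begin{lem}\label{interior}
Let $G\in C^2$ solve \eqref{pde} on a rectangle, with $\varepsilon\le\partial_yG\le\varepsilon^{-1}$, and let $d$ be the distance to the boundary. Then $G$ is smooth, and $|\partial^\gamma G|\le C(\varepsilon,\gamma)\,d^{1-|\gamma|}$ for $|\gamma|\ge2$.
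\end{lem}

\begin{proof}
The bounded function $q=\partial_yG$ weakly solves the uniformly elliptic equation $\partial_t^2q+\partial_y(\pi^2q^{-4}\partial_yq)=0$. The De Giorgi--Nash theorem and iterated Schauder estimates \cite[Chapters 6 and 8]{GT}, applied on balls of radius $d/2$, give $|\partial^\gamma q|\le Cd^{-|\gamma|}$. The remaining derivatives of $G$ are controlled by $\partial_t^2G=-\pi^2q^{-4}\partial_yq$.
\end{proof}

\section{Proofs of the Concentration Estimates}\label{sec:conc}

Here we derive Theorems~\ref{upper} and~\ref{lower} from Proposition~\ref{model} below, whose proof occupies Section~\ref{sec:model}.

\subsection{Comparison With Barriers}

\begin{definition}
Let $r\ge1$ be an integer and $z\in\RR\times\ZZ$. A function $\phi$ is \emph{$(\varepsilon,\delta,r)$-regular at $z$} if it is smooth on $\cB_{3r}(z)$ and satisfies there
\[
\varepsilon\le\partial_y\phi\le\varepsilon^{-1},\qquad|\partial^\gamma\phi|\le\delta r^{1-|\gamma|}\quad\text{for $2\le|\gamma|\le5$}.
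\]
\end{definition}

In this subsection $\delta$, $c$ and $C$ depend only on $\varepsilon$.

\begin{prop}\label{model}
There are $\delta,c,C>0$ with the following property. If $r\ge C$ and $\phi$ is $(\varepsilon,\delta,r)$-regular at $z$, then there are a smooth function $V$ and a $V$-ensemble $Y$ on $\cB_r(z)$ such that
\[
(\partial_xV)(t,\phi(t,y))=\cN\phi(t,y)\quad\text{on $\cB_{2r}(z)$},\qquad
\PP\big[\,|Y-\phi|\le K\text{ on }\cB_r(z)\big]\ge1-e^{-cK}
\]
for every $K\ge C\log r$.
\end{prop}

\begin{lem}\label{onestep}
Let $\phi$ be as in Proposition~\ref{model}, let $C\log r\le K\le cr$, and let $\cB\subseteq\cB_r(z)$ be a box. Suppose that $\cN\phi\le0$ within distance $K/\varepsilon$ of $\cB$. If $\fb\le\phi$ on $\partial\cB$, then $\fQ^\fb[X\le\phi+2K\text{ on }\cB]\ge1-2e^{-cK}$.
\end{lem}

\begin{proof}
Let $E$ be the event that $|Y-\phi|\le K$ on $\partial\cB$. On $E$, the boundary data of $Y$ on $\cB$ dominate $\fb-K$. Moreover, every point between the two extreme paths of these data has the form $(t,\phi(t,y))$, with $(t,y)$ within $K/\varepsilon$ of $\cB$. So $\partial_xV\le0$ at such points. By Lemma~\ref{mono}, the law of $Y$ given $E$ dominates that of $X-K$. Hence the failure probability is at most $\PP[Y\not\le\phi+K]/\PP[E]\le2e^{-cK}$.
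\end{proof}

Taking $\phi$ affine gives the following.

\begin{cor}\label{flat}
Let $\ell$ be affine with $\varepsilon\le\partial_y\ell\le\varepsilon^{-1}$, let $\cB$ have sides at most $r$, and let $C\log r\le K\le cr$. If $|\fb-\ell|\le h$, then $\fQ^\fb[\,|X-\ell|\le h+2K\text{ on }\cB]\ge1-4e^{-cK}$.
\end{cor}

The next proposition allows the scale of regularity to vary from point to point.

\begin{prop}\label{barrier}
There are $\delta,c,C>0$ with the following property. Let $\cB$ be a box with sides at most $n$, and let $K\ge C\log n$. Suppose that for each $z\in\cB\cap(\RR\times\ZZ)$ there is an integer $r\in[CK,n]$ such that $\phi$ is $(\varepsilon,\delta,r)$-regular at $z$ and
\[
\cN\phi\le-CKr^{-2}\qquad\text{on $\cB\cap\cB_r(z)$}.
\]
If $\fb\le\phi$ on $\partial\cB$, then $\fQ^\fb[X\le\phi+4K\text{ on }\cB]\ge1-e^{-cK}$.
\end{prop}

\begin{proof}
Let $E_m$ be the event that $X\le\phi+mK$ on $\cB$. All paths lie below the top one, so $E_m$ holds surely once $mK\ge n/\varepsilon$. Fix $m\ge5$ and a point $z$ with scale $r$, and set
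\[
\phi^*(w)=\phi(w)+(m-4)K+4K|w-z|^2r^{-2}.
\]
Since $K/r$ is small, $\phi^*$ is $(\varepsilon/2,2\delta,r)$-regular at $z$. On $\cB_{3r}(z)$ we have $|\cN\phi^*-\cN\phi|\le C'Kr^{-2}$ and $|\nabla\cN\phi|\le C'r^{-2}$, where $C'$ depends only on $\varepsilon$. So if $C$ is large, then $\cN\phi^*\le0$ within distance $2K/\varepsilon$ of the box $\cB'=\cB\cap\cB_r(z)$.

We have $\phi^*\ge\phi$ everywhere, and $\phi^*\ge\phi+mK$ on $\partial\cB_r(z)$. Therefore $E_m$ implies $X\le\phi^*$ on $\partial\cB'$. Condition on the boundary data of $\cB'$ and apply Lemma~\ref{onestep}. Except with probability $2e^{-cK}$, the event $E_m$ implies $X\le\phi^*+2K\le\phi+(m-1)K$ within distance $1$ of $z$.

A union bound over $O(n^2)$ points $z$ gives $\PP[E_m\setminus E_{m-1}]\le Cn^2e^{-cK}$. Summing over the $O(n)$ relevant values of $m$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}

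Constants now depend on $\varepsilon$ and $B$. Subtracting an affine function of $t$, we may assume that $G$ and $\partial_tG$ vanish at the center $z_c$ of $\fR$. Let $\fR'=[0,T]\times[0,1+n^{-1}]$, and let $X$ be the rescaled bridge ensemble on the box $n\fR'$. It suffices to prove the bounds with $K$ replaced by $CK$.

\begin{proof}[Proof in the smooth case]
The rectangle $\fR$ is convex, so Whitney's theorem \cite[Chapter VI]{Ste} extends $G$ to the plane with Lipschitz derivatives up to order four, and with bounds independent of $T$. Mollify the extension at scale $n^{-2}$ to obtain $\widehat G$. Then $\|\widehat G\|_{C^5}\le C$, and $|\widehat G-G|\le Cn^{-2}$ on $\fR$. Also $|\cN\widehat G|\le Cn^{-1}$ on $\fR'$, and $\varepsilon/2\le\partial_y\widehat G\le2/\varepsilon$ within distance $c$ of $\fR'$. Set
\[
\phi(t,y)=n\widehat G(t/n,y/n)+n\varkappa+C+MK(B^2-t^2n^{-2}).
\]
This dominates the boundary data of $X$. It is $(\varepsilon/2,\delta,r)$-regular at each point of $n\fR'$ for $r=\lfloor c_1n\rfloor$, if $c_1$ is small. Finally, $\cN\phi\le(C-2MK)n^{-2}$ on $n\fR'$. For a large constant $M$, Proposition~\ref{barrier} applies and gives the bound.
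\end{proof}

\begin{proof}[Proof in the rough case]
Set $\omega=MK/n$ and $\tau=M'K/n$, for constants $1\ll M\ll M'$ chosen below. We first move the boundary away by a dilation. The function
\[
\widetilde G(z)=(1-\tau)^{-1}G\big(z_c+(1-\tau)(z-z_c)\big)
\]
solves \eqref{pde} on a larger rectangle $\widetilde\fR$, with the same bounds on its $y$-derivative. Let $d$ be the distance to $\partial\widetilde\fR$. Since $T\ge B^{-1}$, we have $d\ge c\tau$ on $\fR'$. Integrating Lemma~\ref{interior} along segments from $z_c$ gives $|\nabla G(z)|\le C\log(2B/\dist(z,\partial\fR))$. Integrating again gives
\begin{equation}\label{dilate}
|\widetilde G-G|\le C\tau\log n\qquad\text{on $\overline\fR$}.
\end{equation}

Next we construct a supersolution of the linearized equation. The linearization of $\cN$ at $\widetilde G$ is $\mathcal L=\partial_t^2+\partial_y(\mathsf a\,\partial_y)$, where $\mathsf a=\pi^2(\partial_y\widetilde G)^{-4}$. Let $w=\sum_{i=1}^4(d_i+\tau)^{-2}$, where the $d_i$ are the distances to the sides of $\widetilde\fR$. Hardy's inequality gives $\int w\zeta^2\le16\int|\nabla\zeta|^2$ for $\zeta\in H^1_0(\widetilde\fR)$. So for a small $c_0=c_0(\varepsilon)$, the quadratic form of $-\mathcal L-c_0w$ is coercive. There is then a solution of
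\[
\mathcal L\eta+c_0w\eta=0,\qquad\eta-1\in H_0^1(\widetilde\fR).
\]
Testing against the negative part of $\eta-1$ shows that $\eta\ge1$.

Rescale a ball of radius $d/2$ to unit size. By Lemma~\ref{interior}, the coefficients of this equation then have bounded derivatives of every order. The Harnack and Schauder estimates give $|\partial^\gamma\eta|\le Cd^{-|\gamma|}\eta$. Hence $\psi=\log\eta-\min_{\fR'}\log\eta$ satisfies
\[
|\partial^\gamma\psi|\le Cd^{-|\gamma|}\quad(1\le|\gamma|\le5),\qquad
\mathcal L\psi=-c_0w-(\partial_t\psi)^2-\mathsf a(\partial_y\psi)^2\le-c_0w .
\]
In particular, $0\le\psi\le C\log n$ on $\fR'$. Where $d\ge c\tau/2$, we have $w\ge cd^{-2}$ and $\omega/d\le CM/M'$. If $M'/M$ is large, it follows that there
\[
\cN(\widetilde G+\omega\psi)=\omega\mathcal L\psi+O(\omega^2d^{-3})\le-c\,\omega d^{-2}.
\]

Now set $\phi(z)=n(\widetilde G+\omega\psi)(z/n)+n\varkappa+Cn\tau\log n$. By \eqref{dilate}, it dominates the boundary data of $X$. For a small constant $c_1$, it is $(\varepsilon/2,\delta,r)$-regular at each $z\in n\fR'$ with $r=\lfloor c_1n\,d(z/n)\rfloor$. Moreover, $r\ge cc_1M'K$, and $\cN\phi\le-cc_1^2MKr^{-2}$ on $\cB_r(z)$. Choose $c_1$, then $M$, then $M'$, so that Proposition~\ref{barrier} applies. It gives $x_j(t)\le G(t,j/n)+\varkappa+CKn^{-1}\log n$ for all $j$ and $t$, with probability at least $1-e^{-cK}$.
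\end{proof}

\subsection{Proof of Theorem~\ref{lower}}

We first show that a logarithmic deviation has only a polynomial cost.

\begin{lem}\label{cost}
There are absolute constants $C_0$ and $C$ such that the following holds for $r\ge C$ and $K=C_0\log r$. If $\fb'$ is $K$-flat on $\cB_r$, then $\fQ^{\fb'}[X_0(0)\ge3K]\ge r^{-C}$.
\end{lem}

\begin{proof}
Let $\varrho=(t^2+y^2/\pi^2)^{1/2}$ and $\zeta=\chi(\log\varrho/\log r)$. Here $\chi:\RR\to[0,1]$ is smooth, equal to $1$ on $(-\infty,0.9]$ and to $0$ on $[0.95,\infty)$. Then
\[
|\partial^\gamma\zeta|\le Cr^{-0.9|\gamma|},\qquad(\partial_t^2+\pi^2\partial_y^2)\zeta=\chi''\cdot(\varrho\log r)^{-2}.
\]
So $\phi=y+6K\zeta$ is $(\frac12,\delta,r)$-regular at $0$, it equals $y$ on $\partial\cB_r$, and
\begin{equation}\label{force}
\iint_{\cB_{2r}}|\cN\phi|\le CK/\log r+CK^2r^{-0.7}\le C .
\end{equation}

Take $V$ from Proposition~\ref{model}, with $C_0$ large. Averaging over the boundary data of $Y$, we find a $K$-flat $\fb$ with $\fQ_V^\fb[\,|X-\phi|\le K]\ge\frac12$. Let $A=\{X_0(0)\ge5K\}$, and let $E$ be the event that $|X_j(t)-j|\le7K$ on $\cB_r$. Then $\fQ_V^\fb[A\cap E]\ge\frac12$, while $\fQ^\fb[E]\ge\frac12$ by Corollary~\ref{flat}.

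On $E$, each point $x$ lies between $j$ and $X_j(t)$ for at most $14K+1$ labels $j$. So \eqref{force} gives
\[
\Big|\sum_j\int\big(V(t,X_j(t))-V(t,j)\big)\,dt\Big|\le CK\qquad\text{on $E$}.
\]
It follows that $\frac12\le\fQ_V^\fb[A\cap E]\le e^{2CK}\fQ^\fb[A]/\fQ^\fb[E]$. Thus $\fQ^\fb[A]\ge r^{-C}$. Since $\fb'\ge\fb-2K$, Lemma~\ref{mono} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $r=\lfloor n^\theta\rfloor$, where $\theta<\frac15$ is so small that $r^{-C}\ge n^{-1/5}$ in Lemma~\ref{cost}. Choose at least $cn^{4/5}$ points $(T/2,j/n)$ with $n/4\le j\le3n/4$, whose labels are $3r$ apart. At each of them, consider the box $\cB_r$ in the coordinates \eqref{zoom}. These boxes are disjoint. By Lemma~\ref{interior}, the rescaled limit shape is within $Cr^2/n=o(1)$ of $y$ on each of them.

If $\mathsf D\le\varepsilon K/2n$, then every box has $K$-flat boundary data and central value below $3K$. The boxes are independent given their boundary data. So this event has probability at most $(1-n^{-1/5})^{cn^{4/5}}\le e^{-n^{1/2}}$.
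\end{proof}

\section{Concentrating Ensembles With a Given Profile}\label{sec:model}

The goal of this section is Proposition~\ref{model}. We work in the alcove $\mathbb A=\{0<x_1<\dots<x_N<\pi\}$, with $N$ large. Let $\mathbb W$ be the following finite measure on paths $\lambda:[0,1]\to\mathbb A$. Start from Lebesgue measure, run $N$ independent Brownian motions of variance $N^{-1}$, and discard the trajectories that leave $\mathbb A$. All constants in Sections~\ref{sec:constr}--\ref{sec:dyn} are absolute.

\begin{prop}\label{alcove}
There are absolute constants $\delta,c,C>0$ with the following property. Let $\Phi$ be smooth on $[0,1]^2$, equal to $\pi y$ near $y=0$ and $y=1$, with $\|\Phi-\pi y\|_{C^5}\le\delta$. Then there are a smooth function $V$ with $(\partial_xV)(t,\Phi)=\cN\Phi$, and a probability measure of the form
\begin{equation}\label{nuform}
d\nu=w_0(\lambda(0))\,w_1(\lambda(1))\exp\Big(-N\sum_j\int_0^1V(t,\lambda_j(t))\,dt\Big)\,d\mathbb W,
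\end{equation}
such that, for all $K\ge C\log N$,
\[
\nu\Big[\max_j\sup_t|\lambda_j(t)-\Phi(t,j/N)|>K/N\Big]\le e^{-cK}.
\]
If $\Phi=\pi y$, then $\nu$ is the rescaled stationary confined process.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{model}]
We may assume that $z=0$ and $\phi(0)=\partial_t\phi(0)=0$. Let $a=\partial_y\phi(0)$ and $N=2\lceil100\varepsilon^{-2}r\rceil$. Let $\chi$ be a cutoff equal to $1$ on $[-2,2]^2$ and supported in $(-3,3)^2$. Set $\widetilde\phi=ay+\chi(\cdot/r)(\phi-ay)$ and
\[
\Phi(s,y)=\frac\pi2+\frac{\pi}{aN}\,\widetilde\phi\Big(\frac{a^2N}{\pi^2}\big(s-\tfrac12\big),\,N\big(y-\tfrac12\big)\Big).
\]
By Taylor's theorem, $\|\Phi-\pi y\|_{C^5}\le C(\varepsilon)\delta$. So Proposition~\ref{alcove} applies for small $\delta$. Sample $\lambda$ from $\nu$, and set
\[
Y_j(t)=\frac{aN}\pi\Big(\lambda_{j+N/2}\big(\tfrac12+\tfrac{\pi^2t}{a^2N}\big)-\frac\pi2\Big).
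\]
The underlying Brownian motions now have variance $1$. By \eqref{nuform}, $Y$ is an ensemble on $\cB_r$ for the potential $\pi^2a^{-2}V$, written in the new coordinates. This change of coordinates multiplies both $\partial_xV$ and $\cN\Phi$ by $\pi^3a^{-3}N^{-1}$. Both claims follow.
\end{proof}

\subsection{Construction of the Measure}\label{sec:constr}

Define a density $\rho$ and a velocity $u$ by
\[
\rho(t,\Phi)=1/\partial_y\Phi,\qquad u(t,\Phi)=\partial_t\Phi .
\]
Extend them in $x$ to smooth $2\pi$-periodic functions, with $\rho$ even and $u$ odd. Primes denote $x$-derivatives. The chain rule gives
\begin{equation}\label{euler}
\partial_t\rho+(u\rho)'=0,\qquad(\partial_tu+uu'-\pi^2\rho\rho')(t,\Phi)=\cN\Phi .
\end{equation}

Let $\cH$ be the conjugate function operator, so $\cH1=0$, $\cH\cos kx=\sin kx$ and $\cH\sin kx=-\cos kx$. Set $v=\pi\cH\rho$ and $b=u-v$. The function $\pi\rho+\ii v$ extends holomorphically to the unit disk, with value $1$ at the origin. Considering its square, and using \eqref{euler}, we get
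\begin{equation}\label{hilb}
2\pi\cH(\rho v)=v^2-\pi^2\rho^2+1,\qquad\partial_tv=-\pi\cH(u\rho)' .
\end{equation}
The classical formula $\PV\int_0^\pi\frac{\cos ky\,dy}{\cos y-\cos x}=\frac{\pi\sin kx}{\sin x}$ shows that, for smooth odd periodic $q$,
\begin{equation}\label{pv}
\PV\int_0^\pi\frac{\rho(y)\sin x}{\cos y-\cos x}\,dy=v(x),\qquad
\PV\int_0^\pi\frac{q(y)\sin y}{\cos y-\cos x}\,dy=\pi\cH q(x).
\end{equation}

Let $\Delta=|\det[\sqrt{2/\pi}\sin kx_j]_{j,k=1}^N|$ on $\mathbb A$. It is an eigenfunction of the Laplacian, $\Delta^2$ is a probability density, and
\[
\Delta\propto\prod_j\sin x_j\prod_{i<j}(\cos x_i-\cos x_j).
\]
Let $\xi=\sum_j\delta_{x_j}-N\rho\,dx$, a signed measure of total mass zero on $[0,\pi]$. For smooth odd periodic $q$, define
\[
\kappa_q(x,y)=\frac{q(x)\sin x-q(y)\sin y}{\cos y-\cos x},\qquad
Q_q=\frac12\iint\kappa_q\,d\xi\,d\xi+\frac12\int q(x)\cot x\,d\xi .
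\]
We have $\kappa_q(x,x)=q'+q\cot x$. Symmetrizing the sum over pairs and using \eqref{pv}, we obtain
\begin{equation}\label{key}
\begin{aligned}
\sum_i\Big(q(x_i)\,\partial_i\log\Delta+\tfrac12q'(x_i)\Big)
&=\frac12\sum_{i,j}\kappa_q(x_i,x_j)+\frac12\sum_iq(x_i)\cot x_i\\
&=Q_q+N\sum_i\big(qv-\pi\cH(q\rho)\big)(x_i)+\mathrm{const}.
\end{aligned}
\end{equation}
Here and below, ``const'' may depend on $t$ and $N$ but not on $x$.

Let $A$ and $U$ be the primitives of $b$ and $-2v$ that vanish at $x=0$. Define a trial function and a probability density on $\mathbb A$ by
\[
\Psi_t=\Delta\,e^{N\sum_jA(t,x_j)},\qquad P_t=Z_t^{-1}\Delta^2e^{N\sum_jU(t,x_j)} .
\]
By \eqref{key} with $q=b$,
\begin{equation}\label{defect}
\mathcal E:=\frac{(\partial_t+\frac1{2N}\nabla^2)\Psi}{\Psi}=Q_b+N\sum_jV(t,x_j)+\mathrm{const},
\qquad V:=\partial_tA+\tfrac12b^2+bv-\pi\cH(b\rho).
\end{equation}
The first identity in \eqref{hilb} gives $V=\partial_tA-\pi\cH(u\rho)+\frac12(u^2-\pi^2\rho^2+1)$. The second then gives $V'=\partial_tu+uu'-\pi^2\rho\rho'$. Thus $V'(t,\Phi)=\cN\Phi$ by \eqref{euler}.

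Finally, define
\[
d\mathbb M=P_0(\lambda(0))\,\frac{\Psi_1(\lambda(1))}{\Psi_0(\lambda(0))}\,e^{-\int_0^1\mathcal E\,dt}\,d\mathbb W,
\qquad d\nu\propto e^{\int_0^1Q_b\,dt}\,d\mathbb M .
\]
By the Feynman--Kac formula, $\mathbb M$ is a probability measure. It is the law of the diffusion started from $P_0$ with generator $L=\frac1{2N}\nabla^2+\frac1N\nabla\log\Psi\cdot\nabla$. By \eqref{defect}, $\nu$ has the form \eqref{nuform}. If $\Phi=\pi y$, then $b=v=0$, and $\nu=\mathbb M$ is the stationary Doob transform by $\Delta$.

\subsection{Estimates at a Fixed Time}

\begin{lem}\label{static}
If $\delta$ is small, the following hold for every $t\in[0,1]$.
\begin{enumerate}
\item $\Ent_{P_t}(F^2)\le4N^{-1}\int|\nabla F|^2\,dP_t$ for smooth $F$.
\item $\int e^{32|Q_b|}\,dP_t+\int e^{32|Q_u|}\,dP_t\le C$.
\item $P_t[\max_j|x_j-\Phi(t,j/N)|>K/N]\le e^{-cK}$ for $K\ge C\log N$.
\end{enumerate}
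\end{lem}

\begin{proof}
The functions $u$ and $\rho-\pi^{-1}$ are $O(\delta)$ in $C^4$. Hence $v$ and $b$ are $O(\delta)$ in the Sobolev space $H^4$. In particular, $|U''|\le\frac12$.

Write $\cos x_i-\cos x_j=2\sin\frac{x_j-x_i}2\sin\frac{x_j+x_i}2$, and use $(-\log\sin)''\ge1$. We find that the Hessian of $-\log\Delta^2$, evaluated on a vector $w$, is at least
\[
2|w|^2+\tfrac12\sum_{i<j}\big((w_i-w_j)^2+(w_i+w_j)^2\big)\ge N|w|^2 .
\]
So the Hessian of $-\log P_t$ is at least $N/2$ on the convex set $\mathbb A$. The Bakry--\'Emery criterion, in the form of \cite{BL}, gives (1).

We prove (2) and (3) by comparison with $P^\circ=\Delta^2$. This is a determinantal measure with the projection kernel $\frac2\pi\sum_{k\le N}\sin kx\sin ky$, which is bounded by $C\min\{N,|x-y|^{-1}\}$. The number of points in $[0,x]$ has mean
\[
\frac{Nx}\pi-\sum_{k\le N}\frac{\sin2kx}{2\pi k}=\frac{Nx}\pi+O(1)
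\]
and variance at most $C\log N$. It is a sum of independent Bernoulli variables \cite{HKPV}. Bernstein's inequality therefore gives
\begin{equation}\label{flatrigid}
P^\circ\big[\max_j|x_j-\pi j/N|>K/N\big]\le e^{-cK}\qquad\text{for $K\ge C\log N$}.
\end{equation}

Call a random signed measure $\zeta$ of total mass zero \emph{subgaussian} if $\EE\exp(\zeta(F)^2/C)\le2$ for every $1$-Lipschitz $F$. The measure $\xi^\circ=\sum_j\delta_{x_j}-\pi^{-1}N\,dx$ is subgaussian under $P^\circ$. Indeed, $\EE\xi^\circ(F)=O(1)$ by the formula for the mean, and the Hessian bound gives Gaussian concentration on a scale of order one.

For $F=\sum F_{kl}\cos kx\cos ly$, put $\|F\|_*=\sum kl|F_{kl}|$. With $\zeta_k=\zeta(\cos kx)$, we have
\[
\Big|\iint F\,d\zeta\,d\zeta\Big|\le\frac12\sum_{k,l\ge1}kl|F_{kl}|\big(\zeta_k^2k^{-2}+\zeta_l^2l^{-2}\big).
\]
By Jensen's inequality, a subgaussian $\zeta$ therefore satisfies
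\begin{equation}\label{quad}
\EE\exp\Big(32\Big|\iint F\,d\zeta\,d\zeta\Big|+32\Big|\int F_1\,d\zeta\Big|\Big)\le C\qquad\text{if $\|F\|_*+\|F_1'\|_\infty\le c$}.
\end{equation}

Let $\sigma(x)=\Phi(t,x/\pi)$, extended so that $\sigma(x)-x$ is odd and $2\pi$-periodic. It pushes $\pi^{-1}dx$ forward to $\rho\,dx$. Put
\[
F(x,y)=\log\frac{\cos\sigma(x)-\cos\sigma(y)}{\cos x-\cos y},\qquad F_1(x)=\log\frac{\sin\sigma(x)}{\sin x},
\]
so that $F(x,x)=\log\sigma'(x)+F_1(x)$. The pullback of $P_t$ by $\sigma$ has a density with respect to $P^\circ$ that is proportional to
\[
\exp\Big(\sum_{i,j}F(x_i,x_j)+\sum_iF_1(x_i)+N\sum_iU(t,\sigma(x_i))\Big).
\]
The function $\frac2\pi\int_0^\pi F(x,y)\,dy+U(t,\sigma(x))$ is constant, by \eqref{pv} and $U'=-2v$. So the density is proportional to $e^{\Theta}$, where $\Theta=\iint F\,d\xi^\circ d\xi^\circ+\int F_1\,d\xi^\circ$.

Factoring the differences of cosines into sines shows that $\|F\|_{C^4}+\|F_1\|_{C^1}\le C\delta$. The Cauchy--Schwarz inequality gives $\|F\|_*\le C\|F\|_{H^4}$. By \eqref{quad}, the normalized density $e^\Theta/\EE e^\Theta$ is thus bounded in $L^2(P^\circ)$. Another application of Cauchy--Schwarz turns \eqref{flatrigid} into (3). It also shows that $\xi=\sigma_*\xi^\circ$ is subgaussian under $P_t$.

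Finally, for $q=\sin kx$ we have
\[
\kappa_q=\cos kx+\cos ky+2\sum_{l=1}^{k-1}\cos lx\,\cos(k-l)y,\qquad\|(q\cot x)'\|_\infty\le Ck^2 .
\]
So for $q=\sum q_k\sin kx$,
\[
\|\kappa_q\|_*+\|(q\cot x)'\|_\infty\le C\sum k^3|q_k|\le C\|q\|_{H^4}.
\]
Now (2) follows from \eqref{quad}.
\end{proof}

\subsection{Proof of Proposition~\ref{alcove}}\label{sec:dyn}

The following lemma transfers estimates from $P_t$ to path space.

\begin{lem}\label{ltwo}
Let $|\theta|\le2$ and $t\in[0,1]$. Let $F$ be the constant $1$, or a smooth function with compact support in $\mathbb A$. Then
\[
\EE_{\mathbb M}\Big[e^{\theta\int_0^tQ_b\,ds}F(\lambda(t))\Big]\le C\|F\|_{L^2(P_t)} .
\]
\end{lem}

\begin{proof}
Let $F_s(x)=\EE_{\mathbb M}[e^{\theta\int_s^tQ_b}F(\lambda(t))\mid\lambda(s)=x]$. We first check that $F_s$ is smooth up to $\partial\mathbb A$. The product $F_s\Psi_s$ solves a backward heat equation on $\mathbb A$, with Dirichlet conditions and potential $\theta Q_b-\mathcal E$. Under reflection in the faces of $\mathbb A$, the potential extends to a smooth even function on the torus, and the terminal data extend to a smooth odd one. So $F_s\Psi_s$ extends to a smooth odd function. It vanishes on every reflecting hyperplane, and hence it is a smooth multiple of the determinant defining $\Delta$.

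Thus $\partial_sF_s+LF_s+\theta Q_bF_s=0$, and we may integrate by parts against $P_s$ without boundary terms. Since $b-\frac12U'=u$,
\[
L=\frac1{2N}\big(\nabla^2+\nabla\log P_s\cdot\nabla\big)+\sum_iu(x_i)\,\partial_i .
\]
The first operator is symmetric in $L^2(P_s)$. Therefore
\begin{equation}\label{energy}
-\frac d{ds}\int F_s^2\,dP_s=-\frac1N\int|\nabla F_s|^2\,dP_s+\int F_s^2\,(2\theta Q_b-\Gamma)\,dP_s,
\end{equation}
where $\Gamma=\partial_s\log P_s+\sum_i\big(u'(x_i)+u(x_i)\,\partial_i\log P_s\big)$. By \eqref{key} with $q=u$, and since $U'=-2v$,
\[
\Gamma=2Q_u+N\sum_i\big(\partial_sU-2\pi\cH(u\rho)\big)(x_i)+\mathrm{const}.
\]
The function in the sum is constant in $x$, by \eqref{hilb}. As $\int\Gamma\,dP_s=0$, we get $\Gamma=2Q_u-2\int Q_u\,dP_s$.

The entropy inequality bounds the last term of \eqref{energy} by
\[
\tfrac14\Ent_{P_s}(F_s^2)+\tfrac14\Big(\int F_s^2\,dP_s\Big)\log\int e^{8\theta Q_b-4\Gamma}\,dP_s .
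\]
By Lemma~\ref{static}(1), the entropy is absorbed by the gradient term. By Lemma~\ref{static}(2), the logarithm is bounded. Gr\"onwall's inequality now gives $\|F_0\|_{L^2(P_0)}\le C\|F\|_{L^2(P_t)}$. The expectation in the lemma equals $\int F_0\,dP_0$, so we are done.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{alcove}]
Only the concentration bound remains, and we may assume that $K\le\pi N$. Write $I=\int_0^1Q_b\,dt$. Lemma~\ref{ltwo} with $F=1$ gives $\EE_{\mathbb M}e^{2I}\le C$ and $\EE_{\mathbb M}e^{I}\ge(\EE_{\mathbb M}e^{-I})^{-1}\ge c$. So $\nu[E]\le C\,\mathbb M[E]^{1/2}$ for every event $E$. The same lemma with $\theta=0$ gives $\mathbb M[\lambda(t)\in O]\le CP_t[O]^{1/2}$ for open sets $O$. By Lemma~\ref{static}(3), the desired bound therefore holds simultaneously at all times in $N^{-5}\ZZ\cap[0,1]$.

To pass to all times, note that $d\mathbb M/d\mathbb W\le e^{CN^2}$. This follows from $\Delta\le N!$, $Z_0\ge e^{-CN^2}$ and $|\mathcal E|\le CN^2$. Under $\mathbb W$, the event that some path moves by $N^{-1}$ within a time $N^{-5}$ has measure at most $e^{-cN^4}$. The same is then true under $\mathbb M$ and $\nu$, with a smaller $c$.
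\end{proof}

\section{Universality of Bulk Statistics}\label{sec:bulk}

This section proves Theorem~\ref{bulk} and Corollary~\ref{bulkcor}. Constants are absolute, apart from dependence on the observable \eqref{moments}. All scales lie between two positive powers of one parameter, so the term w.o.p.\ is unambiguous. We always apply Corollary~\ref{flat} and Proposition~\ref{barrier} with $K=\log^2r$.

\subsection{Proof of Theorem~\ref{bulk}}

The proof rests on two propositions. The first is proved in Section~\ref{sec:improve}, and the second in Section~\ref{sec:trap}.

\begin{prop}\label{improve}
There are $\vartheta\in(0,\frac1{10})$ and $\delta,C>0$ with the following property. Let $\log^6r\le h\le\delta r$, and let $\ell$ be affine with $|\partial_y\ell-1|\le\frac1{100}$. Let $X$ be a bridge ensemble on $\cB_r$ whose boundary data are within $h$ of $\ell$. Then w.o.p.\ there is a random affine function $\ell'$ with
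\[
|\nabla\ell'-\nabla\ell|\le Ch/r,\qquad|X-\ell'|\le\vartheta^{3/2}h\quad\text{on $\cB_{\vartheta r}$}.
\]
\end{prop}

\begin{prop}\label{terminal}
Let $X$ be a bridge ensemble on $[-r^{1/2},r-r^{1/2}]\times[-r,r]$ with deterministic, $(\log^7r)$-flat boundary data. Let $a\to1$ and $\beta\to0$ as $r\to\infty$. Then $aX(t/a^2)+\beta t$ converges locally to the extended sine process.
\end{prop}

Since the boundary data form an arbitrary sequence, the convergence in Proposition~\ref{terminal} is uniform in them. The same remark applies to Theorem~\ref{bulk}.

\begin{proof}[Proof of Theorem~\ref{bulk}]
Events of overwhelmingly small probability do not affect the limit of \eqref{moments}, because there are only $O(R)$ paths. Let the boundary data be $\delta_RR$-flat, where $\delta_R\to0$ and $\delta_RR\ge\log^6R$. By Corollary~\ref{flat}, w.o.p.\ $|X_j(t)-j|\le2\delta_RR$ on $\cB_R$. Define
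\[
r_0=\lfloor R/2\rfloor,\qquad h_0=2\delta_RR,\qquad r_{k+1}=\lfloor\vartheta r_k\rfloor,\qquad h_{k+1}=\max\{\vartheta^{3/2}h_k,\log^6R\}.
\]
Stop at the first $r_k\le R^{1/10}$, and call the final values $r_*$ and $h_*$. For large $R$ we have $h_*=\log^6R$, because $R(r_*/R)^{3/2}\to0$. Also
\[
\sum_kh_k/r_k\le C\big(\delta_R+R^{-1/10}\log^6R\big)\to0 .
\]

Fix an integer $|j_0|\le R/4$. Apply Proposition~\ref{improve} successively on the boxes $\cB_{r_k}(0,j_0)$, conditioning each time on the boundary data. The last display keeps all gradients within $o(1)$ of $(0,1)$. A union bound shows that w.o.p., for every such $j_0$, the ensemble $X$ is within $h_*$ of an affine function on $\cB_{r_*}(0,j_0)$, whose gradient is $(0,1)+o(1)$.

It remains to locate the paths that pass near the origin. Let $r=\lfloor r_*/2\rfloor$, and let $J$ be the least label with $X_J(-r^{1/2})\ge0$. Then w.o.p.\ $|J|\le R/4$. The event $\{J=j\}$ is determined by the boundary data of the box
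\[
\mathcal D_j=[-r^{1/2},r]\times[j-r,j+r].
\]
So we may condition on $J$ and on the boundary data of $\mathcal D_J$, and $X$ remains a bridge ensemble on $\mathcal D_J$. These data are w.o.p.\ within $h_*$ of some $a(y-y_*)+\beta t$, with $(\beta,a)=(0,1)+o(1)$. The definition of $J$ forces $|y_*-J|\le r^{1/2}$.

Set $X'_j(t)=a^{-1}(X_{j+\lfloor y_*\rfloor}(a^2t)-\beta a^2t)$ and $r'=\lfloor r/2\rfloor$. The domain of $X'$ contains the box $[-\sqrt{r'},r'-\sqrt{r'}]\times[-r',r']$. By Corollary~\ref{flat}, its boundary data on this box are w.o.p.\ $4h_*$-flat, and $4h_*\le\log^7r'$. Paths with labels outside the box then do not contribute to \eqref{moments}. Proposition~\ref{terminal} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bulkcor}]
For (1), put $d=\dist(z_0,\partial\fR)$ and choose $R$ with $n\varkappa+\log^3n\ll R\ll nd$. Use Theorem~\ref{upper} with $K=\log^2n$, together with Lemma~\ref{interior}. They show that the boundary data of \eqref{zoom} on $\cB_R$ are $o(R)$-flat, except with probability $e^{-c\log^2n}$. The exceptional event contributes at most $Cn^ke^{-c\log^2n}$ to \eqref{moments}. Now condition on the boundary data and apply Theorem~\ref{bulk}.

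For (2), let $R/n\to0$ slowly enough. By differentiability, the boundary data on $\cB_R$ are then $o(R)$-flat with probability tending to one. On this event the conditional laws converge, by Theorem~\ref{bulk}. The same argument proves (3).
\end{proof}

\subsection{Comparison With Dyson Brownian Motion}\label{sec:trap}

Let $X$ be a bridge ensemble on $[0,r]\times[-r,r]$ with deterministic $h$-flat boundary data. Assume that $\log^6r\le h\le\delta r$, where $\delta$ is small. Set $N=4r^2$. Extend $a_k=X_k(0)$ to all $|k|\le N$ using unit gaps, so that $|a_k-k|\le h$.

Fix a Lipschitz function $\chi:\RR\to[0,1]$ that vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $(-\frac13,\frac13)$. Let $W^\pm$ be Dyson Brownian motion from the increasing sequence
\[
a_k^\pm=a_k\pm4h\chi(a_k/r).
\]

\begin{lem}\label{trap}
\leavevmode
\begin{enumerate}
\item There is a coupling under which, w.o.p., $W^--10^3ht/r\le X\le W^++10^3ht/r$ on $[0,r]\times[-r,r]$.
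\item If $|j|\le r/10$ and $1\le t\le2r^{1/2}$, then $\EE W_j^+(t)-\EE W_j^-(t)\le Chr^{-1/2}\log r$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), it suffices to couple $X$ with $W^+$ and with $W^-$ separately, since the two couplings can be glued along $X$. By Lemma~\ref{mono}, we need only show that w.o.p.\ $W^++10^3ht/r\ge X$ on the boundary of the box. This is clear at $t=0$. By Lemma~\ref{dbm}(1), w.o.p.\ $W_j^+(t)\ge j-2h$ for $|j|\le2r$ and $t\le r$, which handles $t=r$.

For the side $j=r$, consider the box $[0,r]\times[\lceil r/2\rceil,\lfloor3r/2\rfloor]$ and the function
\[
\phi(t,y)=y+3h-24h\,\frac{(y-r)^2}{r^2}-500h\Big(\frac{2t}r-\frac{t^2}{r^2}\Big).
\]
At $t=0$ we have $W_j^+\ge j+3h\ge\phi$. On the other three sides, $\phi\le y-2h$. The function $\phi$ is regular at scale $r$, and
\[
\cN\phi=\big(1000-48\pi^2(\partial_y\phi)^{-4}\big)hr^{-2}\ge hr^{-2}.
\]
The reflected form of Proposition~\ref{barrier} gives w.o.p.\ $W^+_r(t)\ge\phi(t,r)-4\log^2r\ge r+h-10^3ht/r$. This is the required bound. The side $j=-r$ is handled in the same way.

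For (2), let $\lambda(\theta)$ be the eigenvalue with label $j$ of $A_\theta+H_t$, where
\[
A_\theta=\diag\big(a_k+4\theta h\chi(a_k/r)\big),\qquad\theta\in[-1,1].
\]
It is nondecreasing and Lipschitz in $\theta$, and $\lambda(\pm1)$ has the law of $W_j^\pm(t)$. By Lemma~\ref{dbm}(1), w.o.p.\ $|\lambda(\theta)|\le r/8$ for all $\theta$. Call $k$ \emph{far} if $|a_k|\ge r/4$. For almost every $\theta$ we have $\lambda'(\theta)\le4h\sum_{\rm far}|\psi_k|^2$, where $\psi$ is a unit eigenvector.

Let $D=\diag(|k|+r)$. For a standard Gaussian matrix $Z$, Chevet's inequality \cite[Section 8.7]{Ver} states that $\EE\|MZM\|\le2\|M\|\,\|M\|_{\rm HS}$. Together with Gaussian concentration, it gives w.o.p.
\[
\|D^{-1/2}H_tD^{-1/2}\|^2\le\eta:=Cr^{-1/2}\log r .
\]
We have $(A_\theta-\lambda)\psi=-H_t\psi$, and $|(A_\theta)_{kk}-\lambda|\ge c(|k|+r)$ for far $k$. Hence
\[
c^2\sum_{\rm far}(|k|+r)|\psi_k|^2\le\|D^{-1/2}H_t\psi\|^2\le\eta\,\|D^{1/2}\psi\|^2\le\eta\Big(\sum_{\rm far}(|k|+r)|\psi_k|^2+2r\Big).
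\]
So $\sum_{\rm far}|\psi_k|^2\le C\eta$, and w.o.p.\ $\lambda(1)-\lambda(-1)\le Ch\eta$. This difference never exceeds $8h$, so (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{terminal}]
Shift time by $S=r^{1/2}$, and use the coupling of Lemma~\ref{trap} with $h=\log^7r$. Let $E$ be the event on which Lemma~\ref{trap}(1) holds, and Lemma~\ref{dbm}(1) holds for $W^\pm$. The observation times satisfy $t=S+O(1)$. On $E$, only labels $|j|\le Ch$ contribute to \eqref{moments}, for both $X$ and $W^+$. For these labels,
\[
|X_j(t)-W_j^+(t)|\le W_j^+(t)-W_j^-(t)+Chr^{-1/2}\qquad\text{on $E$}.
\]

The expectation of $W_j^+-W_j^-$ does not depend on the coupling. The complement of $E$ contributes negligibly to it, since the $W_j^\pm(t)$ have second moments polynomial in $r$. So Lemma~\ref{trap}(2) gives $\EE[\mathbf 1_E|X_j(t)-W_j^+(t)|]\le r^{-1/3}$. Consequently, the moments \eqref{moments} of $X$ and $W^+$ differ by $O(h^kr^{-1/3})=o(1)$.

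Lemma~\ref{kernel} applies to $W^+$, since $5h\le S^{1/2}$. It gives the limit of these moments, and its local uniformity accounts for the parameters $a\to1$ and $\beta\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{improve}}\label{sec:improve}

\begin{proof}
Condition on the boundary data, and normalize so that $\ell=y$. The domain then still contains $\cB_{9r/10}$. Put $w(t,j)=(X_j(t)-j)/h$. By Corollary~\ref{flat}, w.o.p.\ $|w|\le2$ on that set. Let $\eta>0$ be a small constant, and take $\delta$ small in terms of $\eta$. Constants written as $C$ do not depend on $\eta$.

\emph{Step 1: Equicontinuity.} Let $r'=\lfloor r/4\rfloor$. For integers $t_0\in[-3r/4,r/2]$ and $|j_0|\le r/2$, consider the box $[t_0,t_0+r']\times[j_0-r',j_0+r']$. Condition on its boundary data, recenter it, and apply Lemma~\ref{trap}(1) with $2h$ in place of $h$. Let $e$ be the function that Lemma~\ref{dbm} associates with the sequence $(a_k)$.

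Let $\eta r\le t\le2\eta r$ and $|j|\le r'/10$. Replacing $a_k$ by $a_k^\pm$ changes $e$ only at distance at least $cr$ from $j$. So it changes $\mathcal P_te(j)$ by at most $Cht/r$. By Lemma~\ref{dbm}(2), w.o.p.
\[
\big|X_{j_0+j}(t_0+t)-j_0-j-\mathcal P_te(j)\big|\le C\Big(\frac{ht}r+\frac{h^2}t+\log^5r\Big)\le C\eta h .
\]
Since $|\nabla\mathcal P_te|\le Ch/(\eta r)$, a union bound over $(t_0,j_0)$ shows that w.o.p.
\begin{equation}\label{equi}
|w(z)-w(z')|\le C\eta\qquad\text{for all $z,z'\in\cB_{r/2}$ with $|z-z'|\le\eta^2r$}.
\end{equation}

\emph{Step 2: Harmonic approximation.} Let $r_1=\lfloor r/2\rfloor$. By \eqref{equi} and inf-convolution, $w(r_1\,\cdot)$ is within $C\eta$ of a function on $\partial\cB_1$ that is bounded by $2$ and has Lipschitz constant $C\eta^{-2}$. Such functions form a compact set in the uniform norm. By Walsh's theorem \cite{Wal}, every continuous function on the boundary of a rectangle is a uniform limit of harmonic polynomials.

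Hence there is a finite family of polynomials $\mathfrak p$, depending only on $\eta$, with the following properties. Each satisfies $(\partial_t^2+\pi^2\partial_y^2)\mathfrak p=0$ and $|\mathfrak p|\le3$ on $\cB_1$. Moreover, w.o.p.\ one of them satisfies $|w-\mathfrak p(\cdot/r_1)|\le C_1\eta$ on $\partial\cB_{r_1}$, where $C_1$ is absolute.

\emph{Step 3: Barriers.} Condition on the boundary data of $\cB_{r_1}$, choose such a $\mathfrak p$, and set
\[
\phi^\pm(t,y)=y+h\,\mathfrak p(t/r_1,y/r_1)\pm\eta h\,(C_1+1-t^2/r_1^2).
\]
These functions enclose the boundary data. For small $\delta$ they are regular at scale $r_1$, and
\[
\pm\cN\phi^\pm=-2\eta hr_1^{-2}+O_\eta(h^2r_1^{-3})\le-\eta hr_1^{-2}.
\]
Since $\eta h\gg\log^2r$, Proposition~\ref{barrier} shows that w.o.p.\ $|w-\mathfrak p(\cdot/r_1)|\le C\eta$ on all of $\cB_{r_1}$.

By interior estimates for harmonic functions, the first two derivatives of $\mathfrak p$ near $0$ are bounded by an absolute constant. Let $\ell'$ be the tangent plane of $y+h\mathfrak p(\cdot/r_1)$ at $0$. Then $|\nabla\ell'-\nabla\ell|\le Ch/r$, and $|X-\ell'|\le C(\vartheta^2+\eta)h$ on $\cB_{2\vartheta r}$. Choose $\vartheta$ and then $\eta$ so that $C(\vartheta^2+\eta)\le\frac12\vartheta^{3/2}$. Undoing the normalization gives the proposition.
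\end{proof}

\section{Universality of Edge Statistics}\label{sec:edge}

We now turn to the wall. There the comparison is simpler than in the bulk, because the wall fixes the labels.

\begin{proof}[Proof of Theorem~\ref{edge}]
Set $r=\lfloor n^{\alpha/4}\rfloor$, $h=r^{1/10}$ and $S=r^{1/2}$. Consider \eqref{zoom} with time shifted by $S$, on the box $[0,r]\times[0,r]$, where $X_0$ is the wall. The rescaled limit shape is within $\eta=Cr^{1+\alpha}n^{-\alpha}=o(1)$ of $y$ on this box. In particular, $|X_0|\le\eta$. By Theorem~\ref{upper}, the boundary data are w.o.p.\ $h$-flat. We condition on such data.

Let $N=20r$. Put $a_j=X_j(0)-X_0(0)$ for $1\le j\le r$, and interpolate linearly up to $a_{N+1}=N$. Then $|a_j-j|\le2h$ for all $j$. Let $W$ be the confined process from $(a_1,\dots,a_N)$, and set $W_0=0$.

We first show that $W$ is rigid. Let $Y$ be the stationary confined process. By Proposition~\ref{alcove} with $\Phi=\pi y$, w.o.p.\ $|Y_j(t)-j|\le h$ for all $j$ and all $t\le2r\le N/\pi^2$. On this event, $Y(0)-3h\le a\le Y(0)+3h$. Confined processes are limits of long bridges, so by Lemma~\ref{mono} they are monotone in their initial data and walls. Comparing $W$ with $Y\pm3h$ gives, w.o.p.,
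\[
|W_j(t)-j|\le4h\qquad\text{for all $j$ and all $t\le2r$}.
\]

Now let $\gamma=10h/r$, and define the bridge ensembles
\[
W_j^\pm(t)=(1\pm\gamma)\,W_j\big(t(1\pm\gamma)^{-2}\big)\pm\eta\pm\gamma t .
\]
We claim that w.o.p.\ $W^-\le X\le W^+$ on the boundary of the box. At $t=0$ and at $j=0$, this follows from $|X_0|\le\eta$. At $j=r$ the dilation moves the path by about $10h$, and at $t=r$ the drift does the same. Both exceed the total error of about $5h$. By Lemma~\ref{mono}, we can therefore couple so that w.o.p.\ $W^-\le X\le W^+$ on the whole box.

For $x>0$, let $\mathsf H(t,x)=\#\{j\ge1:X_j(S+t)\le x\}$. Any finite product of such counts is a nonincreasing function of the paths. Its expectation thus lies between the corresponding expectations for $W^+$ and $W^-$, up to $o(1)$. We have $\gamma S\to0$, $\eta\to0$ and $2h\le S^{1/2}$. So by Lemma~\ref{kernel}, both bounds converge to the same moment of the Bessel process. Approximating the functions $F_i$ in \eqref{moments} uniformly by step functions completes the proof.
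\end{proof}

\appendix

\section{Proofs of Results From Section~\ref{sec:pre}}\label{app}

\subsection{Proof of Lemma~\ref{dbm}}

Let $\mu=\sum_k\delta_{a_k}$ and $m(\omega)=\int(y-\omega)^{-1}\mu(dy)$. Let $\mu_t$ be the free convolution of $\mu$ with a semicircle law, scaled so that its Stieltjes transform satisfies
\[
m_t(\omega-tm(\omega))=m(\omega).
\]
By \cite{Bia}, this identity holds on $\{\omega:\Imag(\omega-tm(\omega))>0\}$, and $\omega\mapsto\omega-tm(\omega)$ maps the closure of that set homeomorphically onto the closed upper half-plane. Let $\gamma_j(t)$ be the quantile of $\mu_t$ with label $j$.

We use the rigidity theorem of Huang--Landon \cite[Corollary 3.2]{HL}. It applies to arbitrary initial data of size $O(N)$ and times $t\le N\log^{-3}N$. In our units it gives, w.o.p.\ and for all such $t$ and all $j$,
\begin{equation}\label{hl}
\gamma_{j-\lceil\log^4N\rceil}(t)-1\le W_j(t)\le\gamma_{j+\lceil\log^4N\rceil}(t)+1 .
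\end{equation}
It remains to locate the quantiles.

Let $\mu^\circ$ be Lebesgue measure on $[-N-\frac12,N+\frac12]$. Then $\mu$ is its image under $y\mapsto y+e(y)$. Put $\mathsf h=\|e\|_\infty$. We claim that
\begin{equation}\label{count}
\mu_t(-\infty,x]=N+x-\mathcal P_te(x)+O(1+\mathsf h^2/t)\qquad\text{if $C\mathsf h<t\le N^{1/2}$ and $|x|\le3N^{1/2}$}.
\end{equation}
We prove this for every bounded $e$, including $e=0$.

On the disk $|\omega-x-\ii\pi t|\le t$, comparison with $\mu^\circ$ gives
\[
m(\omega)=\ii\pi+\epsilon(\omega),\qquad|\epsilon(\omega)|\le C(\mathsf h/t+N^{-1/2})\le1 .
\]
By Brouwer's theorem, the disk contains a solution of $\omega=x+tm(\omega)$.

Let $\mathsf L_t(z)=\int\log(y-z)\,\mu_t(dy)$, with $\Imag\log\in(-\pi,0)$. We have $\mathsf L_t(\omega-tm(\omega))=\mathsf L_0(\omega)+\frac t2m(\omega)^2$, because the two sides have equal derivatives and agree at infinity. Thus
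\[
\pi\mu_t(-\infty,x]=-\Imag\mathsf L_0(\omega)-\tfrac t2\Imag\big(m(\omega)^2\big).
\]
Expanding $\log(y+e(y)-\omega)$ to first order in $e$ gives
\[
-\Imag\mathsf L_0(\omega)=\pi(N+\Real\omega)-\pi\mathcal P_te(x)+O(1+\mathsf h^2/t).
\]
Finally, $\Real\omega=x+t\Real\epsilon$, and $\frac t2\Imag(m^2)=\pi t\Real\epsilon+O(t|\epsilon|^2)$. The terms $\pi t\Real\epsilon$ cancel, which proves \eqref{count}.

Free convolution preserves stochastic order \cite{BV}. So \eqref{count} with $e=0$ gives
\[
\min_k(a_k-k)-C\le\gamma_j(t)-j\le\max_k(a_k-k)+C
\]
for $|j|\le2N^{1/2}$ and all $t\le N^{1/2}$. With \eqref{hl}, this proves (1). Part (2) follows from \eqref{count}, \eqref{hl} and the gradient bound for $\mathcal P_te$. \qed

\subsection{Proof of Lemma~\ref{kernel}}

The kernel formula below goes back to \cite{Joh01,KT}, and the asymptotic analysis is of the same kind as in \cite{GP}.

For Dyson Brownian motion, set
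\[
\Pi(z)=\prod_k(z-a_k),\qquad\mathcal C(z,w)=\frac1{z-w},\qquad\mathsf p_s(y,x)=p_s(y-x).
\]
For the confined process, set
\[
\Pi(z)=\prod_k\Big(\cos\frac{\pi z}N-\cos\frac{\pi a_k}N\Big),\qquad
\mathcal C(z,w)=\frac\pi{2N}\Big(\cot\frac{\pi(z-w)}{2N}+\cot\frac{\pi(z+w)}{2N}\Big),
\]
and let $\mathsf p_s(y,x)=\sum_{l\in\ZZ}\big(p_s(y+2lN-x)-p_s(-y+2lN-x)\big)$ be the Dirichlet heat kernel.

The functions $\Lambda_k(z)=\Pi(z)\mathcal C(z,a_k)/\Pi'(a_k)$ satisfy $\Lambda_k(a_j)=\mathbf 1_{j=k}$. They form a basis of the polynomials of degree at most $2N$ in the first case, and of the span of $\sin(\pi lz/N)$, $1\le l\le N$, in the second. The functions
\[
\varphi_k(t,y)=(2\pi t)^{-1/2}\int_\RR e^{(\ii\zeta-y)^2/2t}\Lambda_k(\ii\zeta)\,d\zeta
\]
solve the backward heat equation with initial values $\Lambda_k$. Their determinant is the space-time harmonic function that defines the Doob transform. Moreover, $\int\mathsf p_t(a_j,y)\varphi_k(t,y)\,dy=\mathbf 1_{j=k}$. By the Eynard--Mehta theorem \cite{EM}, the process is therefore determinantal, with kernel
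\[
\sum_k\mathsf p_s(a_k,x)\,\varphi_k(t,y)-\mathbf 1_{s>t}\,\mathsf p_{s-t}(y,x).
\]

Let $\Sigma$ be the positively oriented boundary of the strip $|\Imag w|<\pi S$. In both cases, the residue theorem gives
\begin{equation}\label{residue}
\sum_k\mathsf p_s(a_k,x)\Lambda_k(z)=\mathbf 1_{|\Imag z|<\pi S}\,\mathsf p_s(z,x)+\frac1{2\pi\ii}\int_\Sigma p_s(w-x)\frac{\Pi(z)}{\Pi(w)}\,\mathcal C(z,w)\,dw .
\end{equation}
Let $s=S+\sigma$ and $t=S+\tau$, with $\sigma,\tau,x,y$ bounded. Substituting $\zeta=Sk$ shows that
\[
\int_{-\pi S}^{\pi S}\frac{e^{(\ii\zeta-y)^2/2t}}{(2\pi t)^{1/2}}\,p_s(\ii\zeta-x)\,d\zeta\longrightarrow\frac1{2\pi}\int_{-\pi}^\pi e^{k^2(\tau-\sigma)/2+\ii k(x-y)}\,dk .
\]
In the confined case one subtracts the same term with $x$ replaced by $-x$, and the images with $l\ne0$ are negligible. So the first term of \eqref{residue} produces the claimed limits. We must show that the second contributes $o(1)$.

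Put $z_*=\ii\pi S$. We claim that
\begin{equation}\label{logder}
\Big|\frac{\Pi'(z)}{\Pi(z)}+\ii\pi\Big|\le CS^{-1/2}+|z-z_*|S^{-3/2}\qquad\text{for $\Imag z\ge S$}.
\end{equation}
In the confined case, the zeros of $\Pi$ can be matched with $\ZZ$ up to an error $S^{1/2}+1$. So $\Pi'/\Pi=\pi\cot\pi z+O(S^{-1/2})$, which gives \eqref{logder}. In the other case, $\Pi'/\Pi$ is within $O(S^{-1/2})$ of $\int(z-y)^{-1}\mu^\circ(dy)$. This integral equals $-\ii\pi+O(|z|/N)$ for $|z|\le N/2$, and it is $O(\log N)$ otherwise. Since $N\ge S^2$, \eqref{logder} again follows.

Let $\mathcal S(z)=\log|\Pi(z)|+\Real(z^2)/2S$, which is invariant under conjugation. Integrating \eqref{logder} gives, for large $S$,
\[
\Big|\mathcal S(z)-\mathcal S(z_*)-\frac{\Real(z-z_*)^2}{2S}\Big|\le C+\frac{|z-z_*|^2}{8S}\qquad\text{for $\Imag z\ge S$}.
\]
The function $|\Pi(\ii\zeta)|$ increases with $\zeta\ge0$. So for $0\le\zeta\le S$,
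\[
\mathcal S(\ii\zeta)\le\mathcal S(\ii S)+S/2\le\mathcal S(z_*)+C-S .
\]
Write $\zeta'=|\zeta|-\pi S$ and $w=\varsigma\pm\ii\pi S$. The last two displays give
\[
\mathcal S(\ii\zeta)-\mathcal S(w)\le C-\frac{\zeta'^2+\varsigma^2}{10S}.
\]
Restoring $\sigma,\tau,x,y$ changes the exponent by $O\big(1+(\zeta^2+|w|^2)S^{-2}\big)$. Hence the second term of \eqref{residue} contributes at most
\[
\frac CS\sum_\pm\iint e^{-(\zeta'^2+\varsigma^2)/20S}\,\big|\mathcal C(\ii\zeta,\varsigma\pm\ii\pi S)\big|\,d\zeta\,d\varsigma .
\]
In both cases, $|\mathcal C|\le CN^{-1}+C\big(\zeta'^2+\dist(\varsigma,2N\ZZ)^2\big)^{-1/2}$. The last display is therefore $O(S^{-1/2})$. \qed

\end{document}
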